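\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{A power saving in the cubic moment of Hardy's function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a question of Ivi\'c, who asked whether the integral over $[0,T]$ of the cube of Hardy's function $Z(t)$ is $O(T^c)$ for some $c<1$. We show that every $c>35/36$ is admissible, also when the three factors are shifted. The main step is a new estimate for trilinear exponential sums with phase $a^2b^2/(2c^2)$.
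\end{abstract}

\maketitle

\section{Introduction}

Ivi\'c \cite{ivic-problems,ivic-book,ivic-survey} asked whether there is a constant $c<1$ such that
\begin{equation}\label{eq:question}
\int_0^T Z(t)^3\dd t=O(T^c).
\end{equation}
Here $Z(t):=\e^{i\theta(t)}\zeta(\tfrac12+it)$ is Hardy's function, with $\theta(t):=\operatorname{Im}\log\Gamma(\tfrac14+\tfrac{it}2)-\tfrac t2\log\pi$. This function is real and has the same modulus as $\zeta(\tfrac12+it)$. Its even moments are thus the usual moments of the zeta function, while its odd moments measure how well its positive and negative values balance.

The first moment is well understood. Ivi\'c \cite{ivic-first} bounded it by $O(T^{1/4+\eps})$, and Korolev \cite{korolev} and Jutila \cite{jutila} showed that it is both $O(T^{1/4})$ and $\Omega_\pm(T^{1/4})$. For the third moment, the best bound that we know of in the literature ignores the sign of $Z$. It comes from the estimate
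\begin{equation}\label{eq:absolute}
\int_0^T|Z(t)|^3\dd t\asymp T(\log T)^{9/4},
\end{equation}
in which the upper bound is due to Bettin, Chandee and Radziwi\l\l\ \cite{bcr}; for the lower bound see \cite{heath-brown}. Ivi\'c \cite{ivic-mellin,ivic-book} also proved the formula
\begin{equation}\label{eq:ivic-formula}
\int_T^{2T}Z(t)^3\dd t=2\pi\sqrt{\tfrac23}\sum_{(T/2\pi)^{3/2}\le n\le (T/\pi)^{3/2}}\frac{d_3(n)}{n^{1/6}}\cos\big(3\pi n^{2/3}+\tfrac\pi8\big)+O(T^{3/4+\eps}),
\end{equation}
where $d_3$ is the ternary divisor function, and he studied a shifted version in \cite{ivic-shift}. The sum in \eqref{eq:ivic-formula} is essentially its own dual under Voronoi summation, so transforming it gains nothing.

In this paper we answer the question \eqref{eq:question} in the affirmative.

\begin{theorem}\label{thm:main}
Let $\eps>0$ and $T\ge2$. Uniformly for real numbers $u_1,u_2,u_3$ with $|u_i|\le T^{1/8}$, we have
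\[
\int_T^{2T}Z(t+u_1)Z(t+u_2)Z(t+u_3)\dd t\ll_\eps T^{35/36+\eps}.
\]
In particular,
\[
\int_0^TZ(t)^3\dd t\ll_\eps T^{35/36+\eps}.
\]
\end{theorem}

The following statements are immediate from Theorem~\ref{thm:main}, partial integration and \eqref{eq:ivic-formula}.

\begin{corollary}
For every $\eps>0$ and either choice of sign,
\[
\int_0^T\max\{\pm Z(t),0\}^3\dd t=\frac12\int_0^T|\zeta(\tfrac12+it)|^3\dd t+O_\eps(T^{35/36+\eps}).
\]
The Mellin transform $\int_1^\infty Z(t)^3t^{-s}\dd t$ is holomorphic for $\operatorname{Re}s>35/36$, and
\[
\sum_{N\le n\le 2^{3/2}N}\frac{d_3(n)}{n^{1/6}}\cos\big(3\pi n^{2/3}+\tfrac\pi8\big)\ll_\eps N^{35/54+\eps}.
\]
\end{corollary}

Thus the positive and the negative values of $Z$ each account for half of the moment \eqref{eq:absolute}, with a power saving in the error. We have not tried to optimize the exponent, and we do not reach the value $3/4$ that appears in \eqref{eq:ivic-formula}.

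The proof reduces Theorem~\ref{thm:main} to smooth exponential sums. With $M\asymp T^{1/2}$ and $e(x):=\e^{2\pi ix}$, the critical one is
\[
\sum_{a,b,c\asymp M}e\Big(\frac{a^2b^2}{2c^2}\Big).
\]
The methods of Fouvry and Iwaniec \cite{fouvry-iwaniec} and of Robert and Sargos \cite{robert-sargos} for monomial phases bound this sum by $M^{5/2+\eps}$, which corresponds to $T^{1+\eps}$ in \eqref{eq:question}. We obtain $M^{22/9+\eps}$. We start with Weyl differencing and Poisson summation in $a$ and $b$, as in the two-dimensional van der Corput method \cite{graham-kolesnik}. The phase is homogeneous of degree two, so the resulting dual phase is almost linear in $c$. The sum over $c$ is then negligible unless a certain algebraic function of four integers is close to an integer. In the remaining cases the small nonlinear term supplies some further cancellation.

To count these cases we majorize them by a positive kernel and apply Poisson summation again. This use of duality comes from the work of Vaughan and Velani \cite{vaughan-velani} and of Huang \cite{huang} on rational points near curves and hypersurfaces. In our setting it returns the leading part of the differenced phase on a much smaller scale. That part is linear in the differencing parameters, and the resulting count can be bounded by the divisor function.

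\section{Background and notation for Hardy's function}\label{sec:background}

We write $\|x\|$ for the distance from $x$ to the nearest integer. We fix $\eps\in(0,\frac1{100})$, on which implied constants may depend. A quantity is \emph{negligible} if it is smaller than every fixed negative power of the large parameter, which is $T$ or $M$. A function on $(0,\infty)^d$, possibly depending on parameters, is \emph{inert} if it is smooth, is supported in a fixed compact set, and each of its derivatives is bounded uniformly in the parameters.

Let $T$ be large, $T/2\le t\le3T$ and $|u|\le T^{1/8}$. Define
\[
\tau:=\Big(\frac t{2\pi}\Big)^{1/2},\qquad \varphi_n(t):=t\log\frac\tau n-\frac t2-\frac\pi8,\qquad z_n(t,u):=n^{-1/2}\Big(\frac\tau n\Big)^{iu}\e^{i\varphi_n(t)}.
\]
Then $\varphi_n'(t)=\log(\tau/n)$, and Stirling's formula gives
\[
\theta(t+u)-(t+u)\log n=\varphi_n(t)+u\log(\tau/n)+O(T^{-3/4}).
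\]
The approximate functional equation \cite[Theorem 4.15]{titchmarsh} states that, for $x,y\ge1$ with $2\pi xy=t$,
\[
\zeta(\tfrac12+it)=\sum_{n\le x}n^{-1/2-it}+\e^{-2i\theta(t)}\sum_{n\le y}n^{-1/2+it}+O(x^{-1/2}+y^{-1/2}).
\]
We apply it at $t+u$ with $x=r\tau$, where $r\asymp1$. Then $y=\tau/r+o(1)$, and so
\begin{equation}\label{eq:afe}
Z(t+u)=\sum_{n\le r\tau}z_n(t,u)+\sum_{n\le\tau/r}\overline{z_n(t,u)}+O(T^{-1/4}).
\end{equation}

Fix a smooth nonincreasing function $V$ with $V=1$ on $(0,1]$ and $V=0$ on $[2,\infty)$. The function $\varrho(x):=V(x)-V(2x)$ is supported in $[\frac12,2]$. For $j\in\Z$, set
\[
Z_j^+(t,u):=\sum_n\varrho\Big(\frac{n}{2^j\tau}\Big)z_n(t,u),\qquad
Z_j^-(t,u):=\sum_n\varrho\Big(\frac{\tau}{2^jn}\Big)\overline{z_n(t,u)}.
\]
Multiplying \eqref{eq:afe} by $-V'(r/r_0)/r_0$, where $r_0\asymp 1$, and integrating over $r$ gives
\[
Z(t+u)=\sum_nV\Big(\frac n{r_0\tau}\Big)z_n(t,u)+\sum_n\Big(1-V\Big(\frac\tau{r_0n}\Big)\Big)\overline{z_n(t,u)}+O(T^{-1/4}).
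\]
The choice $r_0=1$ yields the decomposition
\begin{equation}\label{eq:decomposition}
Z(t+u)=\sum_{j\le0}Z_j^+(t,u)+\sum_{j\ge1}Z_j^-(t,u)+O(T^{-1/4}),
\end{equation}
which has $O(\log T)$ nonzero terms. For bounded $j$ we also have
\begin{equation}\label{eq:reflection}
Z_j^+(t,u)=Z_j^-(t,u)+O(T^{-1/4}),\qquad \int_{T/2}^{3T}|Z_j^\pm(t,u)|^2\dd t\ll T.
\end{equation}
The first relation follows by comparing $r_0=2^j$ with $r_0=2^{j-1}$. For the second, expand the square and integrate the terms with $m\ne n$ once by parts. Their total is $\ll\sum_{m\ne n}(mn)^{-1/2}|\log(m/n)|^{-1}\ll T^{1/2}\log T$, since $m,n\asymp T^{1/2}$.

We shall also use the classical bound $\int_0^TZ(t)^4\dd t\ll T(\log T)^4$; see \cite[Chapter VII]{titchmarsh}.

\section{Stationary phase and auxiliary estimates}\label{sec:auxiliary}

The first part of the next lemma follows from repeated integration by parts. The second follows from \cite[Theorem 7.7.5]{hormander} with $k=2$.

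\begin{lemma}\label{lem:oscillatory}
Let $d\in\{1,2\}$. Let $f$ be a smooth function supported in a fixed compact box $\mathcal D\subset\R^d$, and let $\phi$ be real and smooth on a fixed neighborhood $\mathcal D'$ of $\mathcal D$.
\begin{enumerate}[(a)]
\item Let $\Lambda,L>0$. Suppose that $\partial^\beta f\ll_\beta L^{-|\beta|}$ for all $\beta$. Suppose also that, on the support of $f$, we have $|\nabla\phi|\ge\Lambda$ and $\partial^\beta\phi\ll_\beta|\nabla\phi|L^{1-|\beta|}$ for $|\beta|\ge2$. Then $\int fe(\phi)\ll_N(\Lambda L)^{-N}$ for every $N\ge0$.
\item Suppose that $\nabla\phi(y_0)=0$ for some $y_0\in\mathcal D$, and that $\partial^\beta\phi\ll_\beta1$ and $|\nabla\phi(y)|\gg|y-y_0|$ on $\mathcal D'$. If $s$ is the signature of the Hessian $\phi''(y_0)$, then for $\lambda\ge1$,
\[
\int fe(\lambda\phi)=\frac{f(y_0)\,e(\lambda\phi(y_0)+s/8)}{\lambda^{d/2}|\det\phi''(y_0)|^{1/2}}+O\big(\lambda^{-1-d/2}\|f\|_{C^4}\big).
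\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:almost-linear}
Let $g$ be inert on $(0,\infty)$, let $\psi,F\in\R$, and let $Q\ge1$ and $C\ge Q(1+|F|)$. For every $N\ge2$,
\[
\sum_cg\Big(\frac cC\Big)e\Big(c\psi+\frac{FC}c\Big)\ll_N\frac{C}{(1+|F|)^{1/2}}\,\mathbf 1\Big[\|\psi\|\le\frac{Q(1+|F|)}C\Big]+CQ^{-N}.
\]
\end{lemma}

\begin{proof}
We may assume that $Q$ is large. By Poisson summation the sum equals
\[
C\sum_{m\in\Z}\int g(z)\,e\big(C(\psi-m)z+F/z\big)\dd z.
\]
Each integral is $\ll(1+|F|)^{-1/2}$ by the second derivative test. At most three integers $m$ satisfy $C|\psi-m|\le Q(1+|F|)$. For any other $m$, the integral is $\ll(C|\psi-m|)^{-N}$ by Lemma~\ref{lem:oscillatory}(a).
\end{proof}

Next we record the double large sieve of Bombieri and Iwaniec \cite[Lemma 2.4]{bombieri-iwaniec}, together with a standard spacing estimate.

\begin{lemma}\label{lem:dls}
Let $(x_i)$ and $(y_j)$ be finite sequences in $[-X,X]$ and $[-Y,Y]$, and let $|\alpha_i|,|\beta_j|\le1$. Then
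\[
\Big|\sum_{i,j}\alpha_i\beta_je(x_iy_j)\Big|^2\ll(1+XY)\,\#\{(i,i'):|x_i-x_{i'}|\le Y^{-1}\}\,\#\{(j,j'):|y_j-y_{j'}|\le X^{-1}\}.
\]
\end{lemma}

\begin{lemma}\label{lem:spacing}
Let $X\ge1$ and $\nu>0$. Consider quadruples of positive integers $p\asymp U$, $q\asymp V$, $p'\asymp U'$, $q'\asymp V'$, where $UV\ll X$ and $U'V'\ll X$.
\begin{enumerate}[(a)]
\item If $U=U'$ and $V=V'$, then $O(X^{1+\eps}(1+\nu X))$ of them satisfy $|\log(p/q)-\log(p'/q')|\le\nu$.
\item In general, $O(X^{1+\eps}(1+\nu X))$ of them satisfy $|\log(p/q)-\log(2p'^2/q'^2)|\le\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the integers $pq'$ and $p'q$ are $O(X)$ and differ by $O(\nu X)$, so the divisor bound gives the claim. For (b), divide $\R$ into intervals of length $\nu$. Let $n_i$ and $n_i'$ count the pairs for which $\log(p/q)$, respectively $\log(2p'^2/q'^2)$, lies in the $i$th interval. The required number is at most
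\[
\sum_in_i(n'_{i-1}+n_i'+n'_{i+1})\le3\Big(\sum_in_i^2\Big)^{1/2}\Big(\sum_in_i'^2\Big)^{1/2},
\]
and both sums on the right are bounded by (a).
\end{proof}

The differenced phase will be described by two forms. On $\mathcal U:=(\R^2\setminus\{0\})\times(0,\infty)^2$, define
\begin{equation}\label{eq:forms}
P_\xi(y):=2y_1y_2(\xi_2y_1+\xi_1y_2),\qquad G(\xi,y):=2\xi_1\xi_2(\xi_2y_1+\xi_1y_2)=\ell_\xi\cdot y,
\end{equation}
where $\ell_\xi:=2\xi_1\xi_2(\xi_2,\xi_1)$. Gradients and Hessians of $P_\xi$ are taken with respect to $y$.

\begin{lemma}\label{lem:legendre}
The Hessian $P_\xi''(y)$ has negative determinant on $\mathcal U$, and the map $(\xi,y)\mapsto(\xi,\nabla P_\xi(y))$ is a diffeomorphism from $\mathcal U$ onto an open set $\Omega\subset\R^4$. Write its inverse as $(\xi,\eta)\mapsto(\xi,Y(\xi,\eta))$, and set
\[
\Psi(\xi,\eta):=P_\xi(Y(\xi,\eta))-\eta\cdot Y(\xi,\eta).
\]
Then $\nabla_\eta\Psi=-Y$. Moreover, if $\mathcal K\subset\mathcal U$ is compact, then
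\begin{equation}\label{eq:injective}
|\nabla P_\xi(y)-\nabla P_\xi(y')|\gg_{\mathcal K}|y-y'|\qquad\big((\xi,y),(\xi,y')\in\mathcal K\big),
\end{equation}
and, uniformly in $y$ and $\rho>0$,
\begin{equation}\label{eq:sublevel}
\operatorname{meas}\{\xi:(\xi,y)\in\mathcal K,\ |G(\xi,y)|\le\rho\}\ll_{\mathcal K}\rho.
\end{equation}
\end{lemma}

\begin{proof}
With $x_1=\xi_2y_1$ and $x_2=\xi_1y_2$ we have
\[
P''_\xi(y)=4\begin{pmatrix}\xi_2y_2&x_1+x_2\\x_1+x_2&\xi_1y_1\end{pmatrix},\qquad \det P_\xi''(y)=-16(x_1^2+x_1x_2+x_2^2)<0.
\]
Since $\nabla P_\xi$ is quadratic, $\nabla P_\xi(y)-\nabla P_\xi(y')=P_\xi''\big(\frac{y+y'}2\big)(y-y')$. This proves \eqref{eq:injective} and shows that our local diffeomorphism is injective. The formula for $\nabla_\eta\Psi$ follows from the chain rule. Finally, on $\mathcal K$ at least two of the three linear factors of $G$ are $\gg1$ in absolute value. Hence the set in \eqref{eq:sublevel} lies in three strips of bounded length and of width $O(\rho)$.
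\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We deduce the theorem from the following estimate, which is proved in Section~\ref{sec:trilinear}.

\begin{lemma}\label{lem:trilinear}
Let $A,B,C\gg1$, put $M:=AB/C$, and suppose that $A,B\ll M$. Let $w$ be inert on $(0,\infty)^3$, and let $v_1,v_2,v_3\ll M^{4/9}$ be real. Then
\[
W:=\sum_{a,b,c}w\Big(\frac aA,\frac bB,\frac cC\Big)a^{iv_1}b^{iv_2}c^{iv_3}\,e\Big(\frac{a^2b^2}{2c^2}\Big)\ll(ABC)^{1/2}M^{17/18+O(\eps)}.
\]
\end{lemma}

Let $\mathcal Z(t):=Z(t+u_1)Z(t+u_2)Z(t+u_3)$ and $\Delta:=T^{1/9}$. Choose a smooth function $0\le\omega\le1$ that equals $1$ on $[1,2]$, is supported in $[1-\Delta^{-1},2+\Delta^{-1}]$, and satisfies $\omega^{(j)}\ll_j\Delta^j$. By H\"older's inequality and the fourth moment bound,
\[
\int_T^{2T}\mathcal Z(t)\dd t-\int\omega\Big(\frac tT\Big)\mathcal Z(t)\dd t\ll\Big(\frac T\Delta\Big)^{1/4}T^{3/4+\eps}=T^{35/36+\eps}.
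\]
At the point $iv$, the Mellin transform of $\omega$ is $\ll_N(1+|v|)^{-1}(1+|v|/\Delta)^{-N}$. Fix a smooth function $\omega_0$ supported in $[\frac12,3]$ and equal to $1$ on $[\frac34,\frac52]$. By Mellin inversion, it is enough to prove that
\begin{equation}\label{eq:Iv}
\int\omega_0\Big(\frac tT\Big)\Big(\frac tT\Big)^{iv}\mathcal Z(t)\dd t\ll T^{35/36+O(\eps)}\qquad(|v|\le T^{1/8}).
\end{equation}

Insert \eqref{eq:decomposition} for each of the three factors. The error is $O(T^{3/4+\eps})$, and we are left with $O((\log T)^3)$ integrals indexed by triples $(j_1,j_2,j_3)$. In each of them we expand the three sums and put $t=Ts$. Every term then has a phase $\pm\varphi_a\pm\varphi_b\pm\varphi_c$, a factor $(abc)^{-1/2}$, and an amplitude $f(s)$ that includes the twists by $v$ and the $u_i$. This amplitude satisfies $f^{(j)}\ll_jT^{j/8}$.

For $n$ occurring in $Z_j^\pm$ we have $|\pm\varphi_n'(t)+j\log2|\le\log2$. By Lemma~\ref{lem:oscillatory}(a), the triples with $|j_1+j_2+j_3|\ge4$ are therefore negligible. Consider one of the other triples. If its three signs agree, then all the $j_i$ are bounded, and \eqref{eq:reflection} allows us to reverse one sign at a cost of $O(T^{3/4})$. After reordering the factors, and conjugating if necessary, we may thus assume that the phase is $\varphi_a+\varphi_b-\varphi_c$, where
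\[
a\asymp A,\quad b\asymp B,\quad c\asymp C,\qquad 1\ll A,B,C\ll T^{1/2},\qquad M:=AB/C\asymp T^{1/2}.
\]

Put $s_0:=2\pi a^2b^2/(c^2T)\asymp1$. Then
\[
\varphi_a(Ts)+\varphi_b(Ts)-\varphi_c(Ts)=T\phi(s)-\frac\pi8,\qquad\phi(s):=\frac s2\Big(\log\frac s{s_0}-1\Big).
\]
Lemma~\ref{lem:oscillatory}(b), with $\lambda=T/2\pi$ and $\|f\|_{C^4}\ll T^{1/2}$, gives
\[
T\int f(s)\e^{iT\phi(s)}\dd s=(4\pi Ts_0)^{1/2}f(s_0)\,e\Big(\frac18-\frac{a^2b^2}{2c^2}\Big)+O(1).
\]
Summed with the weights $(abc)^{-1/2}$, the error terms contribute $O(T^{3/4})$. At $s=s_0$ we have $\tau=ab/c$. Hence $f(s_0)$ is an inert function of $(a/A,b/B,c/C)$ multiplied by purely imaginary powers of $a,b,c$ whose exponents are $O(T^{1/8})$. The main terms therefore have total modulus $T^{1/2}(ABC)^{-1/2}|W|$, with $W$ as in Lemma~\ref{lem:trilinear}. This is
\[
\ll T^{1/2}M^{17/18+O(\eps)}\ll T^{35/36+O(\eps)},
\]
which proves \eqref{eq:Iv}. Since $\eps$ is arbitrary, the first assertion of Theorem~\ref{thm:main} follows. The second follows from it by dyadic summation.\qed

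\section{Proof of Lemma \ref{lem:trilinear}}\label{sec:trilinear}

We may assume that $M$ is large and that $A\ge B$. The parameter $R:=M/C$ measures how unbalanced the ranges are. We have
\begin{equation}\label{eq:ranges}
R\gg1,\qquad AB=M^2/R,\qquad M/R\ll B\le A\ll M.
\end{equation}

Suppose first that $R>M^{1/4}$. Here the argument of \cite{fouvry-iwaniec,robert-sargos} suffices. After separating the variables in $w$ by Fourier inversion, we need only bound a sum
\[
W':=\sum_{b\asymp B,\;c\asymp C}\beta_{b,c}\sum_{a\asymp A}\alpha_a\,e\Big(\frac{a^2b^2}{2c^2}\Big),\qquad|\alpha_a|,|\beta_{b,c}|\le1.
\]
Apply the Cauchy--Schwarz inequality in $(b,c)$. Then apply Lemma~\ref{lem:dls} to the points $a^2-a'^2$ and $b^2/(2c^2)$, with $X\asymp A^2$ and $Y\asymp B^2/C^2\gg1$, so that $XY\asymp M^2$. The first count in that lemma is $O(A^{2+\eps})$ by the divisor bound. The second is $O((BC)^{1+\eps})$ by Lemma~\ref{lem:spacing}(a) with $\nu\asymp M^{-2}$. Thus $|W'|^4\ll A^2(BC)^3M^{2+O(\eps)}$. Since $BC\le M^2R^{-3/2}\le M^{13/8}$, we obtain
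\[
W\ll(ABC)^{1/2}(BC)^{1/4}M^{1/2+O(\eps)}\ll(ABC)^{1/2}M^{29/32+O(\eps)},
\]
which is stronger than required.

From now on, suppose that $R\le M^{1/4}$. Let $\mathcal F(a,b,c)$ denote the summand of $W$, extended by zero to $\Z^3$, and put $\kappa:=M^{-4/9}$. We average $W$ over the translations $(a,b)\mapsto(a+2s_1,b+2s_2)$ with integers $0\le s_1\le\kappa A$ and $0\le s_2\le\kappa B$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:weyl}
|W|^2\ll\frac{ABC}{\kappa^2AB}\sum_{|h_1|\le\kappa A}\ \sum_{|h_2|\le\kappa B}|D(h)|,
\end{equation}
where
\begin{align*}
D(h)&:=\sum_{a,b,c}\mathcal F(a+h_1,b+h_2,c)\overline{\mathcal F(a-h_1,b-h_2,c)}\\
&\phantom{:}=\sum_{a,b,c}w_h\Big(\frac aA,\frac bB,\frac cC\Big)e\Big(\frac{2(ab+h_1h_2)(h_2a+h_1b)}{c^2}\Big).
\end{align*}
The weight $w_h$ contains the factors $\big(\frac{a+h_1}{a-h_1}\big)^{iv_1}$ and $\big(\frac{b+h_2}{b-h_2}\big)^{iv_2}$. It is inert because $\kappa v_i\ll1$. We shall prove that
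\begin{equation}\label{eq:goal}
\sum_h|D(h)|\ll ABC\cdot RM^{O(\eps)}.
\end{equation}
As $CR=M$, this and \eqref{eq:weyl} give $|W|^2\ll ABC\cdot M^{17/9+O(\eps)}$, which is the assertion of the lemma.

The term $h=0$ is $O(ABC)$. We divide the other terms into $O(\log M)$ shells
\[
\frac H{2M}<\max\Big\{\frac{|h_1|}A,\frac{|h_2|}B\Big\}\le\frac HM,\qquad 1\ll H\le M^{5/9},
\]
and fix one of them. Define
\[
\lambda:=HM,\quad \sigma:=\frac HM,\quad E:=\lambda\sigma^2=\frac{H^3}M,\qquad (H_1,H_2):=(\sigma A,\sigma B),\quad (K_1,K_2):=\Big(\frac\lambda A,\frac\lambda B\Big).
\]
By \eqref{eq:ranges},
\begin{equation}\label{eq:scales}
H/R\ll H_i\ll H,\qquad K_i\gg H,\qquad K_1K_2=H^2R,\qquad H_1H_2K_1K_2=H^4.
\end{equation}
To $h,k\in\Z^2$ we attach the normalized variables $\xi_i:=h_i/H_i$ and $\eta_i:=k_i/K_i$. On our shell, $\xi$ lies in the compact set $\Xi:=\{\frac12\le\max_i|\xi_i|\le1\}$.

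Apply Poisson summation in $(a,b)$, and substitute $c=Cz$, $a=Azy_1$ and $b=Bzy_2$. In the notation \eqref{eq:forms}, this gives
\begin{equation}\label{eq:poisson}
D(h)=AB\sum_{k\in\Z^2}\sum_cz^2\int w_h(zy,z)\,e\big(\lambda z(P_\xi(y)-\eta^{(z)}\cdot y)\big)\dd y,\qquad \eta^{(z)}:=\eta-\frac{\sigma^2}{z^2}\ell_\xi.
\end{equation}
The variable $y$ is confined to a fixed compact box $\mathcal Y_0\subset(0,\infty)^2$. Fix a compact box $\mathcal Y_1\subset(0,\infty)^2$ containing $\mathcal Y_0$ in its interior. Let $\mathcal P$ be the set of $(h,k)$ with $h$ in the shell and $\eta\in\nabla P_\xi(\mathcal Y_1)$.

If $(h,k)\notin\mathcal P$, then Lemma~\ref{lem:legendre} and compactness give $|\nabla P_\xi(y)-\eta^{(z)}|\gg1+|\eta|$ on $\mathcal Y_0$. Since $\lambda\gg M$, these terms have a negligible sum by Lemma~\ref{lem:oscillatory}(a).

If $(h,k)\in\mathcal P$, we apply Lemma~\ref{lem:oscillatory}(b) at the critical point $Y(\xi,\eta^{(z)})$, as \eqref{eq:injective} permits. For each $h$ there are $O(K_1K_2)$ such $k$. The error terms therefore contribute $O(AB\cdot K_1K_2\cdot C\lambda^{-2})=O(C)$ to $D(h)$, and $O(ABC)$ to \eqref{eq:goal}. By Taylor's formula and $\nabla_\eta\Psi=-Y$, the value of the phase at the critical point is
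\[
\lambda z\Psi(\xi,\eta^{(z)})=c\psi+\frac{E\gamma}z+\lambda\sigma^4r(z),
\]
where $r$ and all its derivatives are bounded, and
\[
\psi=\psi(h,k):=HR\,\Psi(\xi,\eta),\qquad\gamma=\gamma(h,k):=G(\xi,Y(\xi,\eta))\ll1.
\]
Since $\lambda\sigma^4=H^5/M^3\le1$, the factor $e(\lambda\sigma^4r(z))$ can be absorbed into the weight. So the main term attached to $(h,k)$ in \eqref{eq:poisson} is
\[
\frac{AB}\lambda\sum_cg_{h,k}\Big(\frac cC\Big)e\Big(c\psi+\frac{E\gamma C}c\Big),
\]
with $g_{h,k}$ inert. We have $E\le M^{2/3}$ and $C\ge M^{3/4}$, so Lemma~\ref{lem:almost-linear} applies with $Q=M^\eps$. It shows that \eqref{eq:goal} is a consequence of the bound
\begin{equation}\label{eq:Sigma}
\Sigma:=\sum_{(h,k)\in\mathcal P}\frac1{(1+E|\gamma|)^{1/2}}\,\mathbf 1\Big[\|\psi\|\le\frac{M^\eps(1+E|\gamma|)}C\Big]\ll HRM^{1+O(\eps)}.
\end{equation}

By \eqref{eq:scales} we have $\#\mathcal P\ll H^4R$, which proves \eqref{eq:Sigma} when $H\le M^{1/3}$. For larger $H$ we use the following count, whose proof is given in Section~\ref{sec:count}. Put
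\[
\rho_0:=\min\{1,M^2/H^4\}.
\]

\begin{lemma}\label{lem:count}
Suppose that $R\le M^{1/4}$ and $M^{1/3}\le H\le M^{5/9}$. Let $\rho_0\le\rho\ll1$ and $0<\delta\le\frac12$. Then
\[
\mathcal N(\rho,\delta):=\#\{(h,k)\in\mathcal P:|\gamma|\le\rho,\ \|\psi\|\le\delta\}\ll M^{O(\eps)}\big(\rho\delta H^4+\rho^{1/2}RH^3\big).
\]
\end{lemma}

In this range $\rho_0E=\min\{H^3/M,M/H\}\ge1$. Hence, for $\rho\ge\rho_0$, any term of $\Sigma$ with $|\gamma|\le\rho$ has
\[
\|\psi\|\le\delta_\rho:=\frac{2M^\eps\rho E}C=\frac{2M^\eps\rho H^3R}{M^2},
\]
and $\delta_\rho\ll M^{\eps-1/12}$ is less than $\frac12$. The terms with $|\gamma|\le\rho_0$ contribute at most
\[
\mathcal N(\rho_0,\delta_{\rho_0})\ll HRM^{1+O(\eps)}\Big(\frac{\rho_0^2H^6}{M^3}+\frac{\rho_0^{1/2}H^2}M\Big).
\]
Both fractions are at most $1$, by the definition of $\rho_0$. The other terms fall into $O(\log M)$ classes $\rho/2<|\gamma|\le\rho$ with $\rho_0\le\rho\ll1$. Each class contributes
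\[
\ll(\rho E)^{-1/2}\mathcal N(\rho,\delta_\rho)\ll HRM^{1+O(\eps)}\Big(\frac{H^{9/2}}{M^{5/2}}+\frac{H^{1/2}}{M^{1/2}}\Big),
\]
and both fractions are at most $1$ because $H\le M^{5/9}$. This proves \eqref{eq:Sigma}, and with it Lemma~\ref{lem:trilinear}.\qed

\section{Proof of Lemma \ref{lem:count}}\label{sec:count}

The hypotheses imply that $\rho H\ge M^{1/3}$ and $\rho^2H\ge M^{1/9}$. In view of \eqref{eq:scales}, we therefore have
\begin{equation}\label{eq:room}
\rho\min\{H_1,H_2,K_1,K_2\}\gg M^{1/12},\qquad\rho^2HR\gg M^{1/9}.
\end{equation}

Fix a smooth function $\omega_1\ge0$, compactly supported in $\mathcal U$, with $\omega_1=1$ on $\Xi\times\mathcal Y_1$. Fix also a smooth function $0\le\chi\le1$ that is supported in $[-2,2]$ and equals $1$ on $[-1,1]$. Set
\[
f(\xi,y):=\omega_1(\xi,y)\,\chi\big(G(\xi,y)/\rho\big),
\]
so that $\partial^\beta f\ll_\beta\rho^{-|\beta|}$. For $j\in\Z$, define
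\[
S_j:=\sum_{h,k\in\Z^2}f(\xi,Y(\xi,\eta))\,e\big(jHR\,\Psi(\xi,\eta)\big),
\]
where the summand is understood to vanish outside $\Omega$. Let
\[
J:=\big\lfloor\min\{(2\delta)^{-1},\ \rho^{1/2}H/R\}\big\rfloor\ge1.
\]
The Fej\'er kernel $J^{-1}\sum_{|j|<J}(1-|j|/J)e(jx)$ is nonnegative, and it is at least $4/\pi^2$ when $\|x\|\le\delta$. By positivity,
\begin{equation}\label{eq:fejer}
\mathcal N(\rho,\delta)\ll\frac1J\sum_{0\le j<J}|S_j|.
\end{equation}

For $j=0$ we apply Poisson summation in all four variables. The nonzero frequencies are negligible by \eqref{eq:room}, so \eqref{eq:scales} and \eqref{eq:sublevel} give
\begin{equation}\label{eq:S0}
S_0\ll\rho H^4.
\end{equation}

Now let $1\le j<J$ and $\mu:=jHR$. Apply Poisson summation in $k$, and substitute $\eta=\nabla P_\xi(y)$ in the integrals. For $m\in\Z^2$ write $\alpha_i:=K_im_i/\mu$, and put $f_1:=f\,|\det P_\xi''|$. We find that
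\begin{equation}\label{eq:Sj}
S_j=K_1K_2\sum_{m\in\Z^2}\sum_{h\in\Z^2}\int f_1(\xi,y)\,e\big(\mu\Phi_\alpha(\xi,y)\big)\dd y,
\end{equation}
where
\[
\Phi_\alpha(\xi,y):=P_\xi(y)+\nabla P_\xi(y)\cdot(\alpha-y).
\]
We first localize $y$. On the support of $f_1$, the gradient $\nabla_y\Phi_\alpha=P_\xi''(y)(\alpha-y)$ has length $\asymp|\alpha-y|$, and the higher derivatives in $y$ are $\ll1+|\alpha-y|$. Put $L:=M^\eps\mu^{-1/2}$, so that $L=o(\rho)$ by \eqref{eq:room}. We insert the factor $\chi(|y-\alpha|/L)$ in \eqref{eq:Sj}. Lemma~\ref{lem:oscillatory}(a) applies to the complementary part with $\Lambda L\gg M^{2\eps}(1+|\alpha|)$, so the total error is negligible. Only those $m$ with $\alpha_1,\alpha_2\asymp1$ remain, and for each of them $y$ lies in a disc of area $O(M^{2\eps}/\mu)$.

For fixed $m$ and $y$, the phase $\Phi_\alpha$ is linear in $\xi$, so we can write $\mu\Phi_\alpha(\xi,y)=\vartheta_1h_1+\vartheta_2h_2$. By Taylor's formula, the coefficients of $\xi_1$ in $\Phi_\alpha(\xi,y)$ and in $P_\xi(\alpha)$ differ by $O(L^2)$. Using $AB=M^2/R$, we get
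\begin{equation}\label{eq:theta}
\vartheta_1=\frac\mu{H_1}\big(2\alpha_1\alpha_2^2+O(L^2)\big)=\frac{2m_1m_2^2}{j^2}+O\Big(\frac{M^{2\eps}}{H_1}\Big).
\end{equation}
By \eqref{eq:sublevel}, the Fourier transform of $\xi\mapsto f_1(\xi,y)$ at $x\in\R^2$ is $\ll_N\rho(1+\rho|x|)^{-N}$. Poisson summation and \eqref{eq:room} now show that the sum over $h$ is $O(\rho H_1H_2)$, and that it is negligible unless $\|\vartheta_1\|\le M^\eps/(\rho H_1)$.

The main term in \eqref{eq:theta} is $\asymp\mu/H_1$, and $M^{2\eps}/(\rho\mu)=o(1)$. So the last condition provides a positive integer $p$ such that
\begin{equation}\label{eq:dual-count}
\Big|\log\frac p{m_1}-\log\frac{2m_2^2}{j^2}\Big|\ll\frac{M^{2\eps}}{\rho jHR},\qquad
m_1\asymp\frac{jRA}M,\quad m_2\asymp\frac{jRB}M,\quad p\asymp\frac{jRM}A.
\end{equation}
Let $n(j)$ be the number of triples $(m_1,m_2,p)$ satisfying \eqref{eq:dual-count}. Up to a negligible error, we have shown that
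\[
S_j\ll K_1K_2\cdot\frac{M^{2\eps}}\mu\cdot\rho H_1H_2\cdot n(j)=M^{2\eps}\,\frac{\rho H^3}{jR}\,n(j).
\]

Let $j$ run over a dyadic interval $[J_1,2J_1)$, with $j<J$. In \eqref{eq:dual-count} both $pm_1$ and $jm_2$ are $\ll J_1^2R^2$, so Lemma~\ref{lem:spacing}(b) gives
\[
\sum_{j}n(j)\ll M^{O(\eps)}J_1^2R^2\Big(1+\frac{J_1R}{\rho H}\Big),
\qquad\text{and hence}\qquad
\sum_j|S_j|\ll M^{O(\eps)}\big(\rho H^3RJ_1+H^2R^2J_1^2\big).
\]
Summing over the dyadic intervals and using \eqref{eq:fejer} and \eqref{eq:S0}, we arrive at
\[
\mathcal N(\rho,\delta)\ll M^{O(\eps)}\Big(\frac{\rho H^4}J+\rho H^3R+H^2R^2J\Big).
\]
With our choice of $J$, this is $\ll M^{O(\eps)}(\rho\delta H^4+\rho^{1/2}RH^3)$, as claimed.\qed

\end{document}
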